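\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title{Recovery of a fully anisotropic, piecewise analytic elastic medium\\ from the local Dirichlet-to-Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the local dynamical Dirichlet-to-Neumann map of a three-dimensional elastic body determines a piecewise analytic density and all 21 components of a piecewise analytic stiffness tensor. No material symmetry, genericity or curvature condition is imposed, and the interfaces are unknown and merely Lipschitz. Data up to time $T$ determine the medium within slowest-wave travel time $T/2$ of the measurement set, and this bound is sharp. We also prove that any two nonresonant frequencies determine the medium, and that one frequency does not. In the static case the counterexample can be chosen smooth.
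\end{abstract}

\section{Introduction}

We ask whether elastic waves, generated and recorded on a part of the boundary, determine the density and the stiffness tensor of a body made of analytic pieces. In seismic applications neither the interfaces between the pieces nor the type and orientation of the anisotropy are known in advance, and we do not assume any knowledge of them.

Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain and $\Sigma\subset\partial\Omega$ a nonempty open set. The displacement generated by a boundary source $f$ supported in $\Sigma$ solves
\begin{equation}\label{wave}
\begin{cases}
\rho\,\partial_t^2u=\dv(\bC\varepsilon(u))&\text{in }\Omega\times\R,\\
u=f&\text{on }\partial\Omega\times\R,\\
u=0&\text{for }t\le0,
\end{cases}
\end{equation}
where $\varepsilon(u)=\frac12(\nabla u+\nabla u^T)$. With $\nu$ the outer unit normal, the local dynamical Dirichlet-to-Neumann map (DN map) is
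\[
\Lambda_T^\Sigma:f\mapsto(\bC\varepsilon(u))\nu|_{\Sigma\times(0,T)}.
\]
By a \emph{medium} we mean a pair $c=(\rho,\bC)$ of real $L^\infty$ coefficients with
\begin{itemize}
\item (symmetry) $C^{ijkl}=C^{jikl}=C^{klij}$;
\item (positivity) $\rho\ge\delta$ and $\bC\varepsilon:\varepsilon\ge\delta|\varepsilon|^2$ for some $\delta>0$ and all real symmetric $\varepsilon$.
\end{itemize}
For $\lambda\in\R$ we also consider the elliptic problem
\begin{equation}\label{ell}
\M_\lambda v:=\lambda\rho v-\dv(\bC\varepsilon(v))=0\ \text{ in }\Omega,\qquad v=\varphi\ \text{ on }\partial\Omega .
\end{equation}
It describes time-harmonic waves if $\lambda=-\omega^2$, elastostatics if $\lambda=0$, and the Laplace transform of \eqref{wave} if $\lambda>0$. We refer to $\lambda$ as a \emph{frequency}, and call it \emph{nonresonant} if \eqref{ell} is uniquely solvable. In that case we set $\Lambda^\Sigma(\lambda)\varphi=(\bC\varepsilon(v))\nu|_\Sigma$ for $\varphi$ supported in $\Sigma$.

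The first question is that of \emph{boundary determination}. For isotropic media it was settled by Rachele \cite{Ra}; see also \cite{dHNZ0}. De Hoop, Nakamura and Zhai \cite{dHNZ} treated transversely isotropic and orthorhombic tensors with known, suitably placed axes, and constant tensors at a curved boundary. They did not expect a general anisotropic tensor to be recoverable. Recently Ilmavirta, Salo, Schl\"uter and Windisch \cite{ISSW} proved, in every dimension $n\ge2$, that the boundary values of two smooth media with the same dynamical DN map agree if the pair is generic. Their exceptional set is not fully explicit, and they leave normal derivatives open. For static data, Nakamura, Tanuma and Uhlmann \cite{NTU} recovered transversely isotropic tensors with a tilted axis. When the axis is normal to the boundary, the principal symbol of the static DN map does not determine the tensor \cite{NT}.

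The second question is that of \emph{interior determination}. Since Kohn and Vogelius \cite{KV}, the usual route for piecewise analytic coefficients has been to repeat boundary determination at successive interfaces. C\^arstea, Honda and Nakamura \cite{CHN} did this for piecewise constant stiffness tensors with curved interfaces. The main theorems of \cite{dHNZ} give uniqueness from $\Lambda_T^\Sigma$, for $T$ sufficiently large, if each piece is transversely isotropic with a known axis, orthorhombic with known planes and a flat interface, or constant with a curved interface. An unknown subanalytic partition is allowed there for isotropic media and for piecewise constant media with curved interfaces. C\^arstea, Nakamura and Oksanen \cite{CNO} localized the piecewise constant result in time. For isotropic media and data on the whole boundary analyticity is no longer needed: see \cite{OAI,DD} for static data, and \cite{DDDZ} for one positive frequency $\omega$ or finite time.

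We prove the following statements, with no restriction on the anisotropy.
\begin{enumerate}
\item If the medium is smooth near $\Sigma$, then $\rho$, $\bC$ and all their derivatives on $\Sigma$ are determined by $\Lambda_T^\Sigma$ for any $T>0$, and also by $\Lambda^\Sigma(\lambda)$ at two frequencies (Theorem \ref{thm:bd}).
\item A piecewise analytic medium with unknown partition is determined by $\Lambda_T^\Sigma$ wherever the slowest-wave travel time from $\Sigma$ is at most $T/2$ (Theorem \ref{thm:time}). This time cannot be shortened in general (Proposition \ref{prop:sharp}).
\item Such a medium is determined in all of $\Omega$ by $\Lambda^\Sigma(\lambda)$ at any two nonresonant frequencies (Theorem \ref{thm:two}).
\item One frequency does not determine $\bC$, even if $\rho=1$ and $\Sigma=\partial\Omega$. For $\lambda=0$ there are $C^\infty$ counterexamples (Theorem \ref{thm:one}).
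\end{enumerate}
Thus the symmetry and curvature hypotheses of \cite{dHNZ,CNO} can be dropped, and so can the genericity hypothesis of \cite{ISSW} in three dimensions. We do not settle interior uniqueness from dynamical data for anisotropic media that are only smooth.

The main new ingredient is algebraic. The surface impedance tensor $Z$ satisfies a well-known Riccati equation \cite{FM}. Once $Z$ is given, this equation is \emph{linear} in a suitable set of material parameters. We show that the equation and its first $\lambda$-derivative at $\lambda=0$ always have exactly one solution with the symmetries of elasticity. The argument never separates the wave modes, so multiple characteristics cause no difficulty. The analytic part adapts the singular solutions of Alessandrini \cite{Al} and the propagation of data in \cite{CNO}.

In Section \ref{sec:red} we reduce both kinds of data to a local integral estimate. In Section \ref{sec:cont} we continue the data through the region where two media agree. Section \ref{sec:Z} concerns the surface impedance tensor, and Section \ref{sec:rec} contains the theorems. The algebraic lemma and the two counterexamples are proved in the appendices.

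\section{Reduction to a local elliptic estimate}\label{sec:red}

In this section the media are only bounded and measurable. Fields are $\mathbb C^3$-valued, pairings are antilinear in the second argument, and tractions are defined by Green's formula. Let $H^{1/2}_{co}(\Sigma)$ be the closure in $H^{1/2}(\partial\Omega)$ of the fields supported in $\Sigma$, and let $H^{-1/2}(\Sigma)$ be its dual.

For $f\in C_c^\infty((0,\infty);H^{1/2}_{co}(\Sigma))$ let $u^f$ solve \eqref{wave}. For $F\in C_c^\infty((0,\infty);H^{-1}(\Omega))$ let $w^F$ be the solution with body force $F$ and zero boundary values. Subtracting the static solution with the same data and using the energy estimate \cite{LM}, one sees that these solutions belong to $C^\infty(\R;H^1(\Omega))$. Each of their time derivatives is bounded in $H^1(\Omega)$ in terms of the data, uniformly in $t$.

We compare two media $c_1,c_2$ under one of the following hypotheses.
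\begin{itemize}
\item[(T)] $\Lambda^\Sigma_{T,1}=\Lambda^\Sigma_{T,2}$ for some $0<T<\infty$. In this case $\lambda$ ranges over $[1,\infty)$, and a function of $\lambda$ is called \emph{negligible} if it is $O(e^{-\delta\sqrt\lambda})$ for some $\delta>0$.
\item[(F)] $\Lambda_1^\Sigma(\lambda)=\Lambda^\Sigma_2(\lambda)$ at two distinct frequencies $\lambda_1,\lambda_2$, nonresonant for both media. In this case $\lambda$ ranges over $\{\lambda_1,\lambda_2\}$, \emph{negligible} means zero, and we put $T=\infty$.
\end{itemize}
We write $\epsilon(\lambda)$ for any negligible function. In both cases the inverses $\M_{j,\lambda}^{-1}:H^{-1}(\Omega)\to H^1_0(\Omega)$ are bounded uniformly in $\lambda$. For an open set $\mathcal V\subset\Omega$, the interior substitute for equality of the DN maps will be
\begin{equation}\label{inner}
|\langle F_1,(\M_{1,\lambda}^{-1}-\M_{2,\lambda}^{-1})F_2\rangle|\le\epsilon(\lambda)\|F_1\|_{H^{-1}(\Omega)}\|F_2\|_{H^{-1}(\Omega)},\qquad F_1,F_2\in C_c^\infty(\mathcal V).
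\end{equation}
The next lemma is a variant of the Laplace transform argument of \cite{dHNZ0,dHNZ}.

\begin{lemma}\label{lem:lap}
Assume {\rm(T)}. Then $\|\Lambda_1^\Sigma(\lambda)-\Lambda_2^\Sigma(\lambda)\|$ is negligible. If there is $T'>0$ such that $w_1^F=w_2^F$ in $\mathcal V\times(0,T')$ for all $F\in C_c^\infty(\mathcal V\times(0,\infty))$, then \eqref{inner} holds.
\end{lemma}

\begin{proof}
Take $0\le\chi\in C_c^\infty(0,T/2)$ with integral one, and put $f=\chi(t)\varphi$ and $\tau=\sqrt\lambda$. The Laplace transform of the traction of $u_j^f$ is $\tilde\chi(\tau)\Lambda_j^\Sigma(\lambda)\varphi$, where $\tilde\chi(\tau)=\int\chi e^{-\tau t}\dd t\ge e^{-\tau T/2}$. The two tractions agree for $t<T$ and are $O(\|\varphi\|)$ for all $t$. Hence their transforms differ by $O(e^{-\tau T}\|\varphi\|)$, which proves the first claim. For the second, replace $T$ by $T'$ and use $F=\chi(t)F_2$. The Laplace transform of $w_j^F$ is then $\tilde\chi(\tau)\M_{j,\lambda}^{-1}F_2$.
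\end{proof}

A \emph{chart} is a set which, in some Cartesian coordinates, has the form
\[
U=\{x:|x'|<r,\ |x_3-\phi(x')|<r'\}
\]
with $\phi$ Lipschitz. We write $S$ and $U^\pm$ for the subsets where $x_3=\phi(x')$ and $\pm(x_3-\phi(x'))>0$. We speak of a chart \emph{at} $p$ if $p\in S$. A chart can be shrunk around any point of $S$, and $x\mapsto(x',x_3-\phi(x'))$ is a bi-Lipschitz map that flattens it to a cylinder. We set
\[
\mathcal E_{c,\lambda}(u,v)=\bC\varepsilon(u):\overline{\varepsilon(v)}+\lambda\rho\,u\cdot\bar v,\qquad
I_\lambda(u,v)=\int_{U^+}\mathcal E_{c_1-c_2,\lambda}(u,v)\dd x,
\]
noting that $\mathcal E_{c,\lambda}$ is linear in $c$.

\begin{lemma}\label{lem:loc}
Assume {\rm(T)} or {\rm(F)}, and let $U$ be a chart such that either
\begin{itemize}
\item[\rm(a)] $\Omega\cap U=U^+$ and $S\subset\Sigma$, or
\item[\rm(b)] $U\subset\Omega$, $c_1=c_2$ in $U^-$, and \eqref{inner} holds for $\mathcal V=U^-$.
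\end{itemize}
Let $v_1,v_2\in H^1(U^+)$ vanish outside a compact subset of $U$, put $r_j=\M_{j,\lambda}v_j$ in $U^+$, and suppose that $\|v_j\|_{H^1(U^+)}\le1$ and $\|r_j\|_{L^2(U^+)}\le1$. Then
\begin{equation}\label{local}
|I_\lambda(v_1,v_2)|\le\epsilon(\lambda)+C(1+|\lambda|)\big(\|r_1\|_{L^2(U^+)}+\|r_2\|_{L^2(U^+)}\big),
\end{equation}
with $\epsilon$ and $C$ independent of $v_1,v_2$.
\end{lemma}

\begin{proof}
Let $\mathcal B(u,v)=\int_\Omega\mathcal E_{c_1-c_2,\lambda}(u,v)\dd x$. Extend $r_j$ by zero. In case (a) extend $v_j$ by zero to $\Omega$. In case (b) first reflect it evenly across $S$ in the flattened coordinates, and then extend it by zero. In both cases $\mathcal B(v_1,v_2)=I_\lambda(v_1,v_2)$. Put $u_j=v_j-\M_{j,\lambda}^{-1}r_j$. Replacing $v_j$ by $u_j$ changes $\mathcal B$ by at most the last term of \eqref{local}. It remains to show that $\mathcal B(u_1,u_2)$ is negligible.

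In case (a), $\M_{j,\lambda}u_j=0$ in $\Omega$. Therefore $\mathcal B(u_1,u_2)=\langle(\Lambda^\Sigma_1(\lambda)-\Lambda^\Sigma_2(\lambda))v_1,v_2\rangle$, which is negligible.

In case (b), $F_j=\M_{j,\lambda}u_j=\M_{j,\lambda}v_j-r_j$ has compact support in $U^-\cup S$ and norm $O(1+|\lambda|)$ in $H^{-1}$. Translating it downwards and mollifying, we approximate it in $H^{-1}$ by elements of $C_c^\infty(U^-)$. So \eqref{inner} applies to
$\mathcal B(u_1,u_2)=\langle F_1,(\M_{2,\lambda}^{-1}-\M_{1,\lambda}^{-1})F_2\rangle$.
\end{proof}

\section{Continuation of the data}\label{sec:cont}

We now specify the class of media. We denote two-dimensional Hausdorff measure by $\mathcal H^2$.

\begin{definition}\label{def:pa}
A medium $c$ is \emph{piecewise analytic} if there is a closed set $E\subset\overline\Omega$ with $\mathcal H^2(E)=0$ such that at every point of $\overline\Omega\setminus E$ there is a chart $U$ with the following properties: $\Omega\cap U$ equals $U$ or $U^+$, and on each of the sets $U^\pm$ contained in $\Omega$, $c$ is the restriction of a real-analytic function on $U$.
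\end{definition}

After shrinking $U$, these analytic extensions are themselves media.

\begin{rem}
The definition includes both kinds of partitions in \cite{dHNZ}. Let $\overline\Omega=\bigcup\overline{D_\alpha}$, with finitely many disjoint open sets $D_\alpha$, and let $c|_{D_\alpha}$ extend analytically to a neighborhood of $\overline{D_\alpha}$. If the $D_\alpha$ are subanalytic, stratify $\bigcup\partial D_\alpha$ \cite{BM} and let $E$ be the union of the strata of dimension at most one. If they are Lipschitz domains, add $\R^3\setminus\overline\Omega$ to the family and let $E$ consist of the points lying in three or more closures. A Lipschitz domain has density $1/2$ at $\mathcal H^2$-almost every boundary point, so $\mathcal H^2(E)=0$.
\end{rem}

For a constant medium let $\Gamma(\xi)=(\sum_{j,l}C^{ijkl}\xi_j\xi_l)_{i,k}$ be the Christoffel matrix and $\Gamma_{\min}(\xi)$ its least eigenvalue. The support function of the slowness surface,
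\[
N_c(v)=\max\{\xi\cdot v:\Gamma_{\min}(\xi)\le\rho\},
\]
is a norm that depends continuously on $c$. For an isotropic medium it is $|v|$ divided by the shear speed. For a variable medium put
\[
N(x,v)=\lim_{r\to0}\ \operatorname*{ess\,sup}_{y\in\Omega,\ |y-x|<r}N_{c(y)}(v).
\]
This is upper semicontinuous and uniformly comparable to $|v|$. The \emph{length} of a Lipschitz path $\gamma$ is $\int N(\gamma,\gamma')$. A path is \emph{admissible} if it starts on $\Sigma$ and otherwise lies in $\Omega$. The \emph{travel time} $d(x)$ is the infimum of the lengths of admissible paths ending at $x$. It is bounded on $\Omega$.

Let $c_1,c_2$ be piecewise analytic, and let $E$ be the union of their exceptional sets. Lengths will be measured with $c_1$. Let $O$ be the set of points of $(\Omega\cup\Sigma)\setminus E$ near which $c_1=c_2$ almost everywhere. It is open in $\overline\Omega$. Define $d_O$ like $d$, using only paths in $O$, with $\inf\emptyset=\infty$.

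We need a global Holmgren theorem in the spirit of \cite{ET} in which no time is lost at the interfaces. To cross them we extend the coefficients analytically, as in \cite{dHNZ}.

\begin{lemma}\label{lem:uc}
Let $0<T_0<\infty$, and let $w\in C^\infty(\R;H^1(\Omega))$ vanish for $t\le0$. Suppose that, for $t<T_0$, $w$ solves the homogeneous elastic wave equation in $O\cap\Omega$ and has zero trace and traction on $O\cap\Sigma$. Then $w=0$ where $t<T_0-d_O(x)$.

Likewise, if $w\in H^1(\Omega)$ solves $\M_\lambda w=0$ in $O\cap\Omega$ with zero trace and traction on $O\cap\Sigma$, then $w=0$ where $d_O<\infty$.
\end{lemma}

\begin{proof}
We use Holmgren's theorem in its local form \cite{Tr}: a distributional solution of a square system with analytic coefficients that vanishes on one side of a smooth noncharacteristic hypersurface vanishes near the hypersurface. Let $\theta(x)$ be the supremum of those $s\le T_0$ for which $w$ vanishes for $t<s$ on some neighborhood of $x$. The function $\theta$ is lower semicontinuous.

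\step{Step 1.} Suppose that the coefficients are analytic near $p$. Let $N_0$ be a norm, smooth off the origin, with $N_0>N_{c(p)}$ there. Choose $r$ so that the coefficients are analytic and $N_0>N_{c(x)}$ when $N_0(x-p)<2r$. For $N_0(x_0-p)<r$, $t_0+r<\theta(x_0)$ and $0<\delta<r$, consider the increasing compact sets
\[
A_\mu=\big\{(x,t):N_0(x-x_0)\le\mu\big(r-\sqrt{(t-t_0)^2+\delta^2}\big)\big\},\qquad0<\mu\le1 .
\]
They miss $\operatorname{supp}w$ for small $\mu$. A point of first contact would have $x\ne x_0$. At such a point $\partial A_\mu$ is smooth, with conormal $(\xi,\tau)$, where $\xi=\nabla N_0(x-x_0)$ and $|\tau|\le1$. Since $\xi\cdot(x-x_0)=N_0(x-x_0)>N_{c(x)}(x-x_0)$, we have $\Gamma_{\min}(\xi)>\rho\ge\rho\tau^2$. Thus $\partial A_\mu$ is noncharacteristic, and Holmgren's theorem excludes contact.

Letting $\delta\to0$ and varying $t_0$, we obtain $\theta(x)\ge\theta(x_0)-N_0(x-x_0)$ for $x,x_0$ near $p$. As $N_0$ can be arbitrarily close to $N_{c(p)}$, the function $\theta$ is locally Lipschitz where the coefficients are analytic, and
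\begin{equation}\label{grad}
|\nabla\theta(x)\cdot v|\le N_{c(x)}(v)\qquad\text{for a.e.\ $x$ and all $v$}.
\end{equation}

\step{Step 2.} Take a chart $U\subset O\cap\Omega$ as in Definition \ref{def:pa}. By Step 1, $\theta$ is Lipschitz on $U^\pm$, so it has one-sided limits $\theta^\pm(q)\ge\theta(q)$ at each $q\in S$. If $s<\theta^-(q)$, then $w$ vanishes for $t<s$ in the part of $U^-$ near $q$. For these times it therefore solves, in a full neighborhood of $q$, the system whose coefficients are the analytic extension of $c|_{U^+}$. By Step 1 for this system, $\min(\theta,s)$ is continuous near $q$. Hence $\theta(q)\ge s$. The same argument applies with the sides exchanged, so $\theta^\pm(q)=\theta(q)$. Thus $\theta$ is locally Lipschitz in $O\cap\Omega$.

Near a point of $O\cap\Sigma$, the extension of $w$ by zero solves an analytic system for $t<T_0$. Hence $\theta$ tends to $T_0$ at that point. Mollifying $\theta$ and integrating \eqref{grad} along admissible paths in $O$, we find $\theta\ge T_0-d_O$.

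\step{Step 3.} In the elliptic case, solutions of analytic systems are analytic. The extensions used in Step 2 then show that $w$ vanishes near $O\cap\Sigma$, and that the open set of points near which $w$ vanishes is closed in $O\cap\Omega$.
\end{proof}

The next proof follows the scheme of \cite[Section 3]{CNO}.

\begin{proposition}\label{prop:cont}
Assume {\rm(T)} or {\rm(F)}. If $\mathcal V\subset O\cap\Omega$ is open and $d_O\le a<T/2$ on $\mathcal V$, then \eqref{inner} holds.
\end{proposition}

\begin{proof}
Assume (T). By Lemma \ref{lem:uc}, $u_1^f=u_2^f$ in $\mathcal V$ for $t<T-a$. For $F\in C_c^\infty(\mathcal V\times(0,\infty))$, Green's formula gives
\[
\int_0^s\langle F(t),u_j^f(s-t)\rangle\dd t=-\int_0^s\langle(\bC_j\varepsilon(w_j^F(t)))\nu,f(s-t)\rangle\dd t .
\]
Taking $s=T-a$, we see that the tractions of $w_1^F$ and $w_2^F$ agree on $\Sigma$ for $t<T-a$. The difference $w_1^F-w_2^F$ solves the homogeneous equation in $O\cap\Omega$. By Lemma \ref{lem:uc} it vanishes in $\mathcal V$ for $t<T-2a$, and Lemma \ref{lem:lap} gives \eqref{inner}.

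Assume (F). The solutions $v_j$ of \eqref{ell} agree in $\mathcal V$, by Lemma \ref{lem:uc}. For $F\in C_c^\infty(\mathcal V)$ and $w_j=\M_{j,\lambda}^{-1}F$ we have $\langle F,v_j\rangle=-\langle(\bC_j\varepsilon(w_j))\nu,\varphi\rangle$. So $w_1$ and $w_2$ have the same traction on $\Sigma$, and Lemma \ref{lem:uc} gives $w_1=w_2$ in $\mathcal V$.
\end{proof}

\section{The surface impedance tensor}\label{sec:Z}

In this section the media are constant. We recall what we need of the Stroh formalism \cite{Ta}. Let $n=(0,0,1)$, identify $m\in\R^2$ with $(m,0)$, and put
\[
D_{ik}=\sum_{j,l}C^{ijkl}n_jn_l,\qquad R_{ik}=\sum_{j,l}C^{ijkl}m_jn_l,\qquad Q_{ik}=\sum_{j,l}C^{ijkl}m_jm_l .
\]
Then $\Gamma(m+qn)=Dq^2+(R+R^T)q+Q$. We use the parameters
\[
H=D^{-1},\qquad B(m)=D^{-1}R^T,\qquad W(m)=Q-RD^{-1}R^T .
\]
The matrices $H$ and $W(m)$ are real symmetric, and $B(m)$ is real and linear in $m$. The symmetry $C^{ijkl}=C^{ijlk}$ gives $R^Tn=Dm$, $Qn=Rm$ and $R(m)^Tm'=R(m')^Tm$. Hence
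\begin{equation}\label{minor}
B(m)n=m,\qquad W(m)n=0,\qquad B(m)m'=B(m')m\qquad(m,m'\in\R^2).
\end{equation}

The map $\bC\mapsto(H,B,W)$ is injective and has injective differential. Indeed, $(D,R,Q)$ is a smooth function of $(H,B,W)$, and the linear map $\bC\mapsto\Gamma$ is injective. To see the latter, note that $\Gamma=0$ makes $C^{ijkl}$ antisymmetric in $j,l$. It is also symmetric in $i,j$, so it vanishes.

The field $u=v(y_3)e^{\ii m\cdot y}$ has traction amplitude $\sigma=Dv'+\ii R^Tv$ on horizontal planes. The equation $\M_\lambda u=0$ reads
\begin{equation}\label{stroh}
\begin{pmatrix}v\\ \sigma\end{pmatrix}'=\mathcal N\begin{pmatrix}v\\ \sigma\end{pmatrix},\qquad
\mathcal N=\begin{pmatrix}-\ii B&H\\ W+\lambda\rho I&-\ii B^T\end{pmatrix}.
\end{equation}
Let $m\neq0$, and let $\lambda$ be nonnegative or close to zero. Then $\Gamma(m+qn)+\lambda\rho I$ is positive definite for real $q$, so the solutions decaying as $y_3\to+\infty$ form a three-dimensional space. By the energy identity and Plancherel's formula, such a solution vanishes if $v(0)=0$. The decaying solutions are therefore
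\[
u_a=e^{\ii m\cdot y}e^{-y_3K}a,\quad a\in\mathbb C^3,\qquad\text{with}\quad\sigma=-Zv,\quad K=HZ+\ii B .
\]
The eigenvalues of $K$ have positive real parts. The matrix $Z=Z(m,\lambda)$ is the \emph{surface impedance tensor}, and it is analytic in $(m,\lambda)$. Integration by parts gives
\begin{equation}\label{green}
\int_0^\infty\mathcal E_{c,\lambda}\big(u_a,\tilde v(y_3)e^{\ii m\cdot y}\big)\dd y_3=\tilde v(0)^*Za,\qquad\tilde v\in H^1(0,\infty).
\end{equation}
So $Z$ is Hermitian, and it is positive definite for $\lambda\ge0$. The second row of \eqref{stroh} gives the Riccati equation (cf.\ \cite{FM})
\begin{equation}\label{ric}
ZHZ+\ii(ZB-B^TZ)-W-\lambda\rho I=0 .
\end{equation}
We will also use
\begin{equation}\label{fund}
\frac1{2\pi}\int_\R e^{\ii qs}\big(\Gamma(m+qn)+\lambda\rho I\big)^{-1}\dd q=e^{-sK}G,\qquad s\ge0,
\end{equation}
where $G=G(m,\lambda)$ is the value of the left side at $s=0$ and is positive definite. This holds because the left side is continuous and is a decaying solution for $s>0$.

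The following lemma is the key to the paper. It is proved in Appendix \ref{app:alg}.

\begin{lemma}\label{lem:alg}
Let $Z$ be the surface impedance tensor of any constant medium. Let $\hat\rho\in\R$, let $\hat H$ and $\hat W(m)$ be real symmetric matrices, and let $\hat B(m)$ be a real matrix depending linearly on $m$, with
\begin{equation}\label{minor0}
\hat B(m)n=0,\qquad\hat W(m)n=0,\qquad\hat B(m)m'=\hat B(m')m .
\end{equation}
Suppose that for each $m\neq0$
\[
\mathcal R:=Z\hat HZ+\ii(Z\hat B-\hat B^TZ)-\hat W-\lambda\hat\rho I=O(\lambda^2)\qquad\text{as }\lambda\to0 .
\]
Then $\hat\rho=0$, $\hat H=0$, and $\hat B(m)=\hat W(m)=0$ for all $m\ne0$.
\end{lemma}

\begin{rem}
In particular, $(\rho,H,B,W)$ is the unique solution of the linear system formed by \eqref{minor}, equation \eqref{ric} at $\lambda=0$, and its first $\lambda$-derivative there. This is a reconstruction procedure for $(\rho,\bC)$ from $Z(\cdot,0)$ and $\partial_\lambda Z(\cdot,0)$.
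\end{rem}

Let $c_1,c_2$ be constant media, with decaying solutions $u_{1,a},u_{2,b}$. Let $\hat c=(\hat\rho,\hat\bC)$ be real and have the symmetries of a medium, with no sign condition. For an integer $k\ge0$ define the matrix $J$ by
\begin{equation}\label{J}
b^*J(m,\lambda)a=\int_0^\infty y_3^k\,\mathcal E_{\hat c,\lambda}(u_{1,a},u_{2,b})\dd y_3 .
\end{equation}

\begin{proposition}\label{prop:J}
Suppose that either $k=0$ and $\hat c=c_1-c_2$, or $c_1=c_2$. If $J(m,0)=\partial_\lambda J(m,0)=0$ for all $m\ne0$, then $\hat c=0$.
\end{proposition}

\begin{proof}
In the first case $J=Z_1-Z_2$ by \eqref{green}. Subtracting the two equations \eqref{ric}, we see that the differences of the parameters $(\rho,H,B,W)$ satisfy the hypotheses of Lemma \ref{lem:alg} with $Z=Z_1$. Hence $c_1=c_2$.

In the second case let $\hat H,\hat B,\hat W$ be the derivatives of $H,B,W$ in the direction $\hat\bC$. They satisfy \eqref{minor0}, by \eqref{minor}. For any $u=v(y_3)e^{\ii m\cdot y}$,
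\[
\mathcal E_{c,\lambda}(u,u)=(v'+\ii Bv)^*H^{-1}(v'+\ii Bv)+v^*(W+\lambda\rho I)v .
\]
Differentiating in $c$ with $u$ fixed gives
\[
\mathcal E_{\hat c,\lambda}(u,u)=-\sigma^*\hat H\sigma+\ii\sigma^*\hat Bv-\ii v^*\hat B^T\sigma+v^*(\hat W+\lambda\hat\rho I)v .
\]
For $u=u_a$ this equals $-v^*\mathcal Rv$. Therefore $J=-\int_0^\infty s^ke^{-sK^*}\mathcal Re^{-sK}\dd s$. With $\mathcal LX=K^*X+XK$, integration by parts yields $\mathcal L^{k+1}J=-k!\,\mathcal R$. Thus $\mathcal R=O(\lambda^2)$, and Lemma \ref{lem:alg} gives $\hat c=0$.
\end{proof}

\section{Determination of the material parameters}\label{sec:rec}

\subsection{Determination at the boundary}

The next proposition applies both at $\Sigma$ and at an interior interface. As in \cite{Al}, we use solutions whose sources lie just outside $U^+$, so that no smoothness of $S$ is needed.

\begin{proposition}\label{prop:jet}
In the setting of Lemma \ref{lem:loc}, suppose that $c_1|_{U^+}$ and $c_2|_{U^+}$ extend smoothly to $U$. Then the two extensions agree to infinite order on $S$.
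\end{proposition}

\begin{proof}
Denote the extensions by $c_1,c_2$. We argue by induction on $k\ge0$, assuming that the derivatives of $c_1-c_2$ of order less than $k$ vanish on $S$. By Rademacher's theorem and continuity, it suffices to treat the derivatives of order $k$ at a point of $S$ where $\phi$ is differentiable. After a rigid motion this point is the origin, the tangent plane is $x_3=0$, and the indicator function of $h^{-1}U^+$ tends to that of $\R^3_+=\{y_3>0\}$ as $h\to0$, locally uniformly off that plane.

If $k\ge1$, the derivatives of $c_1-c_2$ of order $k-1$ vanish on $S$, so their tangential derivatives vanish at the origin. Hence, for every $k\geq0$,
\begin{equation}\label{taylor}
h^{-k}(c_1-c_2)(hy)\to y_3^k\,\hat c,\qquad|h^{-k}(c_1-c_2)(hy)|\le C|y|^k,
\end{equation}
where $\hat c=\partial_3^k(c_1-c_2)(0)/k!$. We must show that $\hat c=0$. Let $K_j$, $G_j$ and $J$ be formed with the constant media $c_j(0)$ and this $\hat c$. By Proposition \ref{prop:J} it is enough to prove
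\begin{equation}\label{goal}
J(m,0)=\partial_\lambda J(m,0)=0,\qquad m\neq0 .
\end{equation}

Fix a cutoff $\chi\in C_c^\infty(U)$ with small support, equal to one near the origin. Change $c_j$ away from $\operatorname{supp}\chi$ into a smooth medium on $\R^3$, constant outside a compact set. Let $a_j\in\mathbb C^3$ and $z_j'\in\R^2$ be arbitrary.

\step{Case {\rm(T)}.} Let $F_j(y)=\psi(y'-z_j')\eta(y_3)a_j$, with $\psi\in C_c^\infty(\R^2)$ and $\eta\in C_c^\infty(-\infty,0)$. Let $V_j^h\in H^1(\R^3)$ solve
\[
\rho_j(hy)V_j^h-\dv\big(\bC_j(hy)\varepsilon(V_j^h)\big)=F_j ,
\]
and write $V_j=V_j^0$. By Korn's inequality these problems are uniformly coercive. Their coefficients converge boundedly and pointwise, so $V_j^h\to V_j$ in $H^1$. Conjugation by $e^{\mu\min(|y|,r)}$ changes the form by $O(\mu)$, uniformly in $r$. Letting $r\to\infty$, we get $\|e^{\mu|y|}V_j^h\|_{H^1}\le C$ for a small fixed $\mu>0$.

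Put $\lambda=h^{-2}$ and $v_j(x)=\chi(x)V_j^h(x/h)$. For small $h$ the source $F_j(x/h)$ vanishes in $U^+$. Hence $\|v_j\|_{H^1}=O(h^{1/2})$ and $\|\M_{j,\lambda}v_j\|_{L^2(U^+)}=O(h^\infty)$. From \eqref{local} and \eqref{taylor},
\[
0=\lim_{h\to0}h^{-1-k}I_\lambda(v_1,v_2)=\int_{\R^3_+}y_3^k\,\mathcal E_{\hat c,1}(V_1,V_2)\dd y .
\]
By \eqref{fund}, for $y_3>0$ the Fourier transform of $V_j$ in $y'$ is
\[
(\mathcal F\psi)(m)\,e^{-\ii m\cdot z_j'}e^{-y_3K_j}A_ja_j,\qquad A_j=\int\eta(s)e^{sK_j}G_j\dd s,
\]
with $K_j,G_j$ evaluated at $(m,1)$. By Plancherel's formula, the Fourier transform of the integrable function $|\mathcal F\psi|^2a_2^*A_2^*JA_1a_1$ vanishes at $z_1'-z_2'$, which is arbitrary. So this function vanishes for $m\ne0$. Given $m$, choose $\psi$ with $\mathcal F\psi(m)\ne0$, and choose $\eta$ so close to a point mass that $A_1,A_2$ are invertible. Then $J(m,1)=0$. Since $J(sm,s^2\lambda)=s^{1-k}J(m,\lambda)$ for $s>0$, it follows that $J=0$ for all $\lambda>0$. This gives \eqref{goal}.

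\step{Case {\rm(F)}.} We use the following standard properties of the kernel $\mathcal G$ of a classical pseudodifferential operator of order $\mu\ge0$ on $\R^3$. First, off the diagonal and locally uniformly,
\[
|\partial_x^\beta\mathcal G(x,z)|\le C_\beta|x-z|^{-3-\mu-|\beta|};
\]
this holds for every order $\mu>-3$ \cite[Ch.~VI, \S4]{St}. Second, for $y\ne z$, the function $h^{3+\mu}\mathcal G(hy,hz)$ converges with its $y$-derivatives to the inverse Fourier transform of the principal symbol at $x=0$, evaluated at $y-z$. This follows by applying the first property to the part of order $\mu-1$.

Put $M=k+2$. For $\lambda\in\{\lambda_1,\lambda_2\}$ let $\mathcal P_{j,\lambda}$ be a properly supported parametrix of $\M_{j,\lambda}$ on $\R^3$. Let $\mathcal G_{j,\lambda}$ be the kernel of $\mathcal P_{j,\lambda}(-\partial_1^2-\partial_2^2)^M$. This operator has order $2M-2$ and principal symbol $|\xi'|^{2M}\Gamma_j^{-1}$. By the resolvent identity, its divided difference between $\lambda_1$ and $\lambda_2$ has order $2M-4$ and principal symbol $-\rho_j|\xi'|^{2M}\Gamma_j^{-2}$. These two symbols are the value and the $\lambda$-derivative at $\lambda=0$ of $|\xi'|^{2M}(\Gamma_j+\lambda\rho_jI)^{-1}$. With $z_j=(z_j',-1)$, define
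\[
v_{j,\lambda}(x)=h^{2M+1}\chi(x)\mathcal G_{j,\lambda}(x,hz_j)a_j,\qquad\dot v_j=\frac{v_{j,\lambda_2}-v_{j,\lambda_1}}{\lambda_2-\lambda_1}.
\]

For small $h$ we have $|y-z_j|\ge1/2$ on $h^{-1}U^+$. On this set $v_{j,\lambda}(hy)$, $h^{-2}\dot v_j(hy)$ and their first $y$-derivatives are bounded by $C(1+|y|)^{1-2M}$. On $\R^3_+$ the two functions converge, with first derivatives, to limits $V_j$ and $\dot V_j$. By \eqref{fund}, the Fourier transforms of $V_j$ and $\dot V_j$ in $y'$ are the value and the $\lambda$-derivative at $\lambda=0$ of
\begin{equation}\label{ft}
|m|^{2M}e^{-\ii m\cdot z_j'}e^{-y_3K_j}A_ja_j,\qquad\text{where now }A_j=e^{-K_j}G_j .
\end{equation}

Off the diagonal, $\M_{j,\lambda}\mathcal G_{j,\lambda}$ coincides with a kernel that is smooth across the diagonal. Also, $\nabla\chi$ is supported away from the origin. Thus $\|\M_{j,\lambda}v_{j,\lambda}\|_{L^2(U^+)}=O(h^{2M+1})$, while $\|v_{j,\lambda}\|_{H^1(U^+)}=O(h^{1/2})$. By \eqref{local}, $I_\lambda(v_{1,\lambda},v_{2,\lambda})=O(h^{2M+1})$ at both frequencies. Taking the divided difference, we get
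\[
I_{\lambda_1}(\dot v_1,v_{2,\lambda_2})+I_{\lambda_1}(v_{1,\lambda_1},\dot v_2)+\int_{U^+}(\rho_1-\rho_2)\,v_{1,\lambda_2}\cdot\overline{v_{2,\lambda_2}}\dd x=O(h^{2M+1}).
\]
We divide the first estimate by $h^{k+1}$ and the second by $h^{k+3}$. Since $2M+1>k+3$ and $k+2-4M<-3$, dominated convergence gives
\begin{gather*}
\int_{\R^3_+}y_3^k\,\mathcal E_{\hat c,0}(V_1,V_2)\dd y=0,\\
\int_{\R^3_+}y_3^k\big(\mathcal E_{\hat c,0}(\dot V_1,V_2)+\mathcal E_{\hat c,0}(V_1,\dot V_2)+\hat\rho\,V_1\cdot\overline{V_2}\big)\dd y=0 .
\end{gather*}
By \eqref{ft} and Plancherel's formula, these identities state that
\[
\int_{\R^2}e^{-\ii m\cdot(z_1'-z_2')}|m|^{4M}\,a_2^*\,\partial_\lambda^l(A_2^*JA_1)(m,0)\,a_1\dd m=0,\qquad l=0,1,
\]
with absolutely convergent integrals. The points $z_j'$ and the vectors $a_j$ are arbitrary, and $A_1,A_2$ are invertible. This proves \eqref{goal}.
\end{proof}

Case (a) of Lemma \ref{lem:loc} now gives

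\begin{theorem}\label{thm:bd}
Let $c_1,c_2$ be media that are $C^\infty$ up to the boundary near $\Sigma$. Suppose that $\Lambda_{T,1}^\Sigma=\Lambda_{T,2}^\Sigma$ for some $T>0$, or that $\Lambda_1^\Sigma(\lambda)=\Lambda_2^\Sigma(\lambda)$ at two distinct frequencies that are nonresonant for both media. Then $\partial^\alpha\rho_1=\partial^\alpha\rho_2$ and $\partial^\alpha\bC_1=\partial^\alpha\bC_2$ on $\Sigma$ for every multi-index $\alpha$.
\end{theorem}

\subsection{Determination in the interior}

We come to the main results. The two media may have unrelated partitions.

\begin{theorem}\label{thm:time}
Let $c_1,c_2$ be piecewise analytic media with $\Lambda_{T,1}^\Sigma=\Lambda_{T,2}^\Sigma$, and let $d$ be the travel time from $\Sigma$ in the medium $c_1$. Then
\[
\rho_1=\rho_2\quad\text{and}\quad\bC_1=\bC_2\qquad\text{a.e.\ in }\{x\in\Omega:d(x)\le T/2\}.
\]
In particular, the media coincide if $T\ge2\sup_\Omega d$.
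\end{theorem}

\begin{theorem}\label{thm:two}
Let $c_1,c_2$ be piecewise analytic media. If $\Lambda_1^\Sigma(\lambda)=\Lambda_2^\Sigma(\lambda)$ at two distinct frequencies that are nonresonant for both media, then $\rho_1=\rho_2$ and $\bC_1=\bC_2$ a.e.\ in $\Omega$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:time} and \ref{thm:two}]
We use the notation of Section \ref{sec:cont}, with $T=\infty$ for Theorem \ref{thm:two}. Proposition \ref{prop:jet} in case (a) and analyticity give $\Sigma\setminus E\subset O$. We claim that
\begin{equation}\label{claim}
p\in\Omega\setminus E\quad\text{and}\quad\liminf_{x\to p}d_O(x)<T/2\qquad\Longrightarrow\qquad p\in O .
\end{equation}

\step{Step 1.} Call $p\in\Omega\setminus E$ \emph{regular} if a single chart at $p$ satisfies Definition \ref{def:pa} for both media. We first prove \eqref{claim} for such points. Take a small common chart $U$ that misses $E$. Since $d_O$ is locally Lipschitz where it is finite, there is $x\in U\setminus S$ with $d_O(x)$ less than $T/2$ by a margin independent of the size of $U$. We may assume that $x\in U^-$. By analyticity $U^-\subset O$. If $U$ is small enough, then $\sup_{U^-}d_O<T/2$. By Proposition \ref{prop:cont} we are in case (b) of Lemma \ref{lem:loc}. Proposition \ref{prop:jet} and analyticity give $c_1=c_2$ in $U^+$, so $p\in O$.

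It follows that a path of regular points starting at $x$ stays in $O$, provided that its length plus $d_O(x)$ is less than $T/2$. Otherwise its first point outside $O$ would contradict what we have just proved.

\step{Step 2.} Let $p$ be any point as in \eqref{claim}, and let $S_1,S_2$ be the surfaces of charts at $p$ for the two media. Shrink the first chart to a small chart $U$ that lies in the second and misses $E$. The points of $U$ outside $S_1\cap S_2$ are regular. Moreover, $S_1\cap U$ contains a regular point $q$. This is clear if $S_1\cap U\not\subset S_2$. Otherwise $S_1\cap U$ is open in $S_2$, by invariance of domain, so the surfaces coincide near $p$ and $p$ itself is regular.

Any two points of $U\setminus S_1$ can be joined through $q$ by two segments in the flattened coordinates. The resulting path consists of regular points and has length $O(\operatorname{diam}U)$. Choosing $x$ as in Step 1, we conclude that $U\setminus S_1\subset O$ when $U$ is small. Hence $p\in O$. This proves \eqref{claim}. As before, it follows that every admissible path of length less than $T/2$ that misses $E$ lies in $O$.

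\step{Step 3.} Let $\gamma:[0,1]\to\overline\Omega$ be an admissible path of length less than $T/2$ ending at $x$. Write $\Omega$ as $\{x_3>\phi(x')\}$ near $\gamma(0)$. For small $z$ in the cone $z_3>\operatorname{Lip}(\phi)|z'|$, the path $\gamma+z$ lies in $\Omega$. We make it admissible by attaching a vertical segment of length $O(|z|)$ at its start. By upper semicontinuity of $N$, the new path has length less than $T/2$ for small $z$.

This path misses $E$ for almost every $z$. Indeed, since $\mathcal H^2(E)=0$, the set $E-\gamma([0,1])$ is null in $\R^3$ and the vertical projection of $E$ is null in $\R^2$. By Step 2, $x\in\overline O$. Thus $\{d<T/2\}\subset\overline O$. A point with $d(x)=T/2$ is a limit of points with $d<T/2$, as one sees by shortening almost minimizing paths. So it also lies in $\overline O$.

Finally, almost every $x\in\Omega$ is the center of a ball in which both media are analytic. If $x\in\overline O$, they agree in that ball.
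\end{proof}

\subsection{Optimality}

Neither the time in Theorem \ref{thm:time} nor the number of frequencies in Theorem \ref{thm:two} can be reduced in general.

\begin{proposition}\label{prop:sharp}
There are an ellipsoid $\Omega$ and a constant medium $c_1$ with the following property for $\Sigma=\partial\Omega$. For every $T<2\sup_\Omega d$ there is a piecewise constant medium $c_2\ne c_1$ with $\Lambda^\Sigma_{T,1}=\Lambda^\Sigma_{T,2}$.
\end{proposition}

\begin{theorem}\label{thm:one}
Let $\Omega$ be the unit ball, $\Sigma=\partial\Omega$ and $\lambda\in\R$. There are piecewise analytic media $(1,\bC_1)\ne(1,\bC_2)$ for which $\lambda$ is nonresonant and $\Lambda_1^\Sigma(\lambda)=\Lambda_2^\Sigma(\lambda)$. The tensors are transversely isotropic about the radial direction and agree outside the shell $1/2\le|x|\le3/4$. For $\lambda=0$ there is also such a pair with $\bC_1,\bC_2\in C^\infty(\overline\Omega)$ in place of piecewise analyticity.
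\end{theorem}

The proofs are given in Appendices \ref{app:time} and \ref{app:one}.

\appendix

\section{Unique solvability of the linear system}\label{app:alg}

We prove Lemma \ref{lem:alg}. All matrices are evaluated at $\lambda=0$, and $\dot Z=\partial_\lambda Z$. In Steps 1--3, $m\ne0$ is fixed. With $\hat K=\hat HZ+\ii\hat B$, the hypothesis reads
\begin{equation}\label{two}
Z\hat K=\hat W+\ii\hat B^TZ,\qquad\dot Z\hat K+\hat K^*\dot Z=\hat\rho I .
\end{equation}
By \eqref{ric}, the same equations hold without hats. In particular,
\[
\dot Z=\rho\int_0^\infty e^{-sK^*}e^{-sK}\dd s
\]
is positive definite.

\step{Step 1. The density.} Take the adjoint of the first equation in \eqref{two} and apply it to $n$. By \eqref{minor0},
\begin{equation}\label{left}
\hat K^*Zn=\hat Wn-\ii Z\hat Bn=0 .
\end{equation}
Let $w=\dot Z^{-1}Zn\neq0$. The second equation gives $\hat\rho|w|^2=2\operatorname{Re}(w^*\hat K^*\dot Zw)=0$. Hence $\hat\rho=0$, and $\hat K$ is skew-adjoint for the inner product defined by $\dot Z$. So $\hat K$ is diagonalizable with imaginary eigenvalues. Moreover $\dot Z\hat Kw=-\hat K^*Zn=0$, that is, $\hat Kw=0$.

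\step{Step 2. Another null vector.} Write $Z=X+\ii Y$ with $X,Y$ real. Then $X$ is positive definite, and $L=ZX^{-1}\bar Z=X+YX^{-1}Y$ is real. The subspaces
\[
\mathcal X_+=\{(v,-Zv):v\in\mathbb C^3\},\qquad\mathcal X_-=\{(v,\bar Zv):v\in\mathbb C^3\}
\]
are complementary in $\mathbb C^6$. By the first equation in \eqref{two} and its complex conjugate, both are invariant under
\[
\hat{\mathcal N}=\begin{pmatrix}-\ii\hat B&\hat H\\ \hat W&-\ii\hat B^T\end{pmatrix},
\]
which acts on $\mathcal X_+$ as $v\mapsto-\hat Kv$. The same holds without hats.

Put $a=X^{-1}\bar Zn$ and $b=X^{-1}\bar Zm$. Since $Za=Ln$ and $Zb=Lm$ are real,
\[
(2n,0)=(a,-Za)+(\bar a,\bar Z\bar a),\qquad(2m,0)=(b,-Zb)+(\bar b,\bar Z\bar b).
\]
By \eqref{minor0} and \eqref{minor}, $\hat{\mathcal N}(n,0)=0$ and $\mathcal N(n,0)=-\ii(m,0)$. Taking components in $\mathcal X_+$, we obtain
\[
\hat Ka=0,\qquad Ka=\ii b .
\]

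\step{Step 3. Independence of the null vectors.} Suppose that $a=\mu w$ with $\mu\in\mathbb C$, that is, $\dot Za=\mu Zn$. Then $0<a^*\dot Za=\mu\,(Ln)\cdot n$, so $\mu$ is real. The second equation of \eqref{two} without hats now gives
\[
\rho|a|^2=2\operatorname{Re}\big((Ka)^*\dot Za\big)=2\operatorname{Re}\big(-\ii\mu\,(Lm)\cdot n\big)=0,
\]
which is impossible. Hence $a$ and $w$ are independent, and $\hat K$ has rank at most one. Being diagonalizable, it vanishes if its trace does. That trace is imaginary, while $\tr(\hat HZ)$ is real. So $\tr\hat K=\ii\tr\hat B$, and we have shown for every $m\ne0$ that
\begin{equation}\label{trace}
\tr\hat B(m)=0\quad\Longrightarrow\quad\hat K(m)=0 .
\end{equation}

\step{Step 4. The matrix $\hat H$.} The linear function $\tr\hat B$ on $\R^2$ vanishes at some $m_0\ne0$. By \eqref{trace}, $\hat K(m_0)=0$. The real part of this equation is $\hat HX=0$, so $\hat H=0$. The imaginary part then gives $\hat B(m_0)=0$.

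\step{Step 5. The matrices $\hat B$ and $\hat W$.} Let $\ell\in\R^2$ be a unit vector orthogonal to $m_0$. By Step 4 and \eqref{minor0}, $\hat B(m)$ annihilates $m_0$ and $n$, and
\[
\hat B(m)v=(\ell\cdot m)(\ell\cdot v)\,g,\qquad g=\hat B(\ell)\ell\in\R^3 .
\]
Suppose that $g\ne0$. Since $\hat K=\ii\hat B$, \eqref{trace} gives $\ell\cdot g\ne0$. Choose $m=g-g_3n$, so that $\ell\cdot m\ne0$. For this $m$, \eqref{left} says that $g^TZn=0$. Hence $m^TZn=-g_3\,n^TZn$ is real. On the other hand, by \eqref{minor} the $(3,3)$ entry of \eqref{ric} is
\[
(Zn)^*H(Zn)+2\operatorname{Im}(m^TZn)=0 .
\]
The first term is positive, a contradiction. Thus $\hat B=0$, and \eqref{two} gives $\hat W=0$. \qed

\section{Sharpness of the observation time}\label{app:time}

We prove Proposition \ref{prop:sharp}. Let $\rho=1$, and consider orthorhombic tensors with
\[
C^{iiii}=\kappa_i(x)\ge4,\qquad C^{iijj}=-1,\qquad C^{ijij}=C^{ijji}=1\qquad(i\ne j),
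\]
all other components being zero. They satisfy the positivity condition, and \eqref{wave} splits into three scalar Dirichlet problems for
\[
\partial_t^2u_i=\partial_i(\kappa_i\partial_iu_i)+\sum_{j\ne i}\partial_j^2u_i .
\]
Let $c_1$ have $\kappa_1=\kappa_2=\kappa_3=4$. Put $q(x)=(x_1^2/4+x_2^2+x_3^2)^{1/2}$ and $\Omega=\{q<1\}$. From $|\xi|^2\le\Gamma_{\min}(\xi)\le4\xi_1^2+\xi_2^2+\xi_3^2$ we get $q(v)\le N_{c_1}(v)\le|v|$. Hence $\sup_\Omega d=d(0)=1$.

Given $0<T<2$, define $c_2$ by changing $\kappa_1$ to $5$ on $\{q<1-T/2\}$. Only the first component of the wave is affected. Outside the inclusion this component propagates with unit speed for the norm $q$. By finite speed of propagation, in the medium $c_1$ it vanishes in the inclusion for $t\le T/2$. So the solutions in the two media agree up to that time. Afterwards their difference vanishes where $q(x)>1-T+t$. For $t<T$ this is a neighborhood of $\partial\Omega$, so the tractions agree. \qed

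\section{Nonuniqueness at one frequency}\label{app:one}

We prove Theorem \ref{thm:one}. The starting point is the defect of the static principal symbol found in \cite{NT}, which leaves one of the five moduli free. We show that the other four can be adjusted so that the whole DN map stays in a ten-dimensional family. This family consists of impedances that are rational in the degree of the spherical harmonic, by analogy with Bargmann's potentials \cite{Ba}. We work with a small constant density $\rho$. Dividing $(\rho,\bC)$ by $\rho$ at the end gives density one.

\step{Step 1. Separation of variables.} Let $r=|x|$. Split the strain into its radial component $\varepsilon_{rr}$, the tangential vector $\varepsilon_{r\top}$, and the tangential tensor $\varepsilon_\top$, whose trace-free part is $\varepsilon_\top^\circ$. Define $\bC$ by
\[
\bC\varepsilon:\varepsilon=h_1^{-1}(\varepsilon_{rr}+f\tr\varepsilon_\top)^2+4h_2^{-1}|\varepsilon_{r\top}|^2+w(\tr\varepsilon_\top)^2+2g|\varepsilon_\top^\circ|^2,
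\]
where $h_1,h_2,f,w,g$ are functions of $r$. The values
\begin{equation}\label{iso}
h_1=\tfrac12,\qquad f=0,\qquad h_2=w=g=1
\end{equation}
give the isotropic tensor $\bC\varepsilon=2\varepsilon$. All our tensors will be uniformly close to this one. They are therefore positive, and $\lambda$ is nonresonant when $\rho$ is small.

Let $Y$ be a normalized real spherical harmonic of degree $l\ge1$, and let $\kappa^2=l(l+1)$. The operator $\M_\lambda$ preserves the fields
\[
u=v_1(r)Ye_r+\kappa^{-1}v_2(r)\nabla_{S^2}Y+\kappa^{-1}v_3(r)\,e_r\times\nabla_{S^2}Y;
\]
see \cite{NS}. For real $v=(v_1,v_2,v_3)$, the elastic energy of $u$ is the integral over $0<r<1$ of
\begin{multline*}
h_1^{-1}\big(rv_1'+f(2v_1-\kappa v_2)\big)^2+h_2^{-1}\big((rv_2'-v_2+\kappa v_1)^2+(rv_3'-v_3)^2\big)\\
+w(2v_1-\kappa v_2)^2+g(\kappa^2-2)(v_2^2+v_3^2).
\end{multline*}
In this appendix we write this as $(rv'+Bv)^TH^{-1}(rv'+Bv)+v^TWv$, where $v^TWv$ is the second line and
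\[
H=\operatorname{diag}(h_1,h_2,h_2),\qquad B=\begin{pmatrix}2f&-\kappa f&0\\ \kappa&-1&0\\0&0&-1\end{pmatrix}.
\]
With $\sigma=H^{-1}(rv'+Bv)$, the equation $\M_\lambda u=0$ becomes $(r\sigma)'=B^T\sigma+(W+\lambda\rho r^2I)v$. The traction on $\partial\Omega$ has components $\sigma(1)$. Consequently, if a symmetric matrix $Z(r)$ satisfies
\[
rZ'=-Z-ZHZ+ZB+B^TZ+W+\lambda\rho r^2I,
\]
then every solution of
\begin{equation}\label{first}
rv'=(HZ-B)v
\end{equation}
gives a solution $u$ in the punctured ball, with $\sigma=Zv$. For
\[
Z=\begin{pmatrix}\alpha&\kappa\eta&0\\ \kappa\eta&\beta&0\\0&0&\zeta\end{pmatrix}
\]
the equation for $Z$ is
\begin{equation}\label{sys}
\begin{aligned}
r\alpha'&=-h_1\alpha^2-h_2\kappa^2\eta^2+2\kappa^2\eta+(4f-1)\alpha+4w+\lambda\rho r^2,\\
r\eta'&=-\eta(h_1\alpha+h_2\beta)-f\alpha+\beta+(2f-2)\eta-2w,\\
r\beta'&=-h_1\kappa^2\eta^2-h_2\beta^2-2f\kappa^2\eta-3\beta+w\kappa^2+g(\kappa^2-2)+\lambda\rho r^2,\\
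r\zeta'&=-h_2\zeta^2-3\zeta+g(\kappa^2-2)+\lambda\rho r^2 .
\end{aligned}
\end{equation}
For $l=0$ only $v_1$, $\alpha$ and the first equation are needed.

For the values \eqref{iso} and $\lambda\rho=0$, substitution shows that
\begin{equation}\label{eq0}
\eta=\frac{2l-4}{3l+1},\qquad\alpha=2(l-1)-(l+1)\eta,\qquad\beta=2(l-1)-l\eta,\qquad\zeta=l-1
\end{equation}
is a constant solution; it helps to note that $\alpha/2+\beta=2l-1$. For this solution the upper $2\times2$ block of $HZ-B$ has trace $2l$ and determinant $l^2-1$. So $HZ-B$ has the eigenvalues $l-1,l,l+1$ when $l\ge1$. It reduces to the number $1$ when $l=0$.

\step{Step 2. A finite-dimensional family.} We treat $l$ as an indeterminate and try
\[
\alpha=a_1l+a_0+\frac{a_*}{l-p},\qquad\beta=b_1l+b_0+\frac{b_*}{l-p},\qquad\eta=y_0+\frac{y_*}{l-p},\qquad\zeta=z_1l+z_0,
\]
with eleven parameters depending on $r$. The solution \eqref{eq0} has this form, with
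\[
a_1=b_1=\tfrac43,\quad y_0=\tfrac23,\quad z_1=1,\quad p=-\tfrac13,\quad a_*=\tfrac{28}{27},\quad b_*=-\tfrac{14}{27},\quad y_*=-\tfrac{14}9 .
\]
We work near these values, so $p$ is never a nonnegative integer.

The right sides of \eqref{sys} are rational in $l$, with at most a double pole at $p$. Their terms of top degree, namely $l^2,l,l^2,l^2$ respectively, cancel exactly when
\begin{equation}\label{moduli}
\begin{aligned}
h_1a_1^2&=2y_0-h_2y_0^2,&\qquad fa_1&=b_1-y_0(h_1a_1+h_2b_1),\\
w+g&=h_1y_0^2+h_2b_1^2+2fy_0,&g&=h_2z_1^2 .
\end{aligned}
\end{equation}
We \emph{define} $h_1,f,g,w$ by \eqref{moduli}, as analytic functions of the parameters and of $h_2$. At \eqref{eq0} with $h_2=1$ this returns \eqref{iso}. We then impose
\[
rp'=-(h_1a_*+h_2b_*)
\]
and equate the coefficients of $l$, $1$ and $(l-p)^{-1}$ in the partial fraction expansions of \eqref{sys}. The result is an analytic system of ordinary differential equations for the eleven parameters, in which the function $h_2(r)$ is free.

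Only the double poles remain to be checked. Put $\Delta=a_*b_*-p(p+1)y_*^2$. Along a solution of the parameter system, the equations for $\eta$ and $\zeta$ hold exactly. In the equations for $\alpha$ and $\beta$, the left side minus the right side equals $-h_2\Delta/(l-p)^2$ and $-h_1\Delta/(l-p)^2$, respectively. Hence $\mathcal D=\alpha\beta-\kappa^2\eta^2$ satisfies, near $l=p$,
\[
r\mathcal D'=(4f-4)\mathcal D-(h_1\alpha+h_2\beta)\Big(\mathcal D+\frac{\Delta}{(l-p)^2}\Big)+O\Big(\frac1{l-p}\Big).
\]
Here
\[
\mathcal D=\frac{\Delta}{(l-p)^2}+\frac{\Delta_1}{l-p}+O(1),\qquad h_1\alpha+h_2\beta=-\frac{rp'}{l-p}+\tau_0+O(l-p)
\]
for certain functions $\Delta_1,\tau_0$ of the parameters and $h_2$. In the coefficients of $(l-p)^{-2}$ the terms $rp'\Delta_1$ cancel, and we are left with
\[
r\Delta'=(4f-4-2\tau_0)\Delta .
\]
So the hypersurface $\Delta=0$ is invariant, and on it \eqref{sys} holds for all $l$. It contains \eqref{eq0}, and near that point it is a graph over the ten parameters other than $b_*$. Let $\mathbf x\in\R^{10}$ be the deviation of these parameters from \eqref{eq0}. The system takes the form
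\begin{equation}\label{ode}
r\mathbf x'=\Phi(\mathbf x,h_2)+\lambda\rho r^2\mathbf e,\qquad\Phi(0,1)=0,
\end{equation}
with $\Phi$ analytic and $\mathbf e$ a constant vector.

\step{Step 3. The center of the ball.} Take $h_2=1$. If $\lambda=0$, we use the solution $\mathbf x=0$. Otherwise let $A=\partial_{\mathbf x}\Phi(0,1)$, and choose $\mu\in(0,2)$ different from the real parts of the eigenvalues of $A$. Let $P_-$ and $P_+$ be the spectral projections for real parts below and above $\mu$. The operator
\[
F\mapsto\int_0^r(r/s)^AP_-F(s)\frac{\mathrm ds}s-\int_r^1(r/s)^AP_+F(s)\frac{\mathrm ds}s
\]
is a right inverse of $r\partial_r-A$, bounded for the norm $\sup_{0<r\le1}r^{-\mu}|F(r)|$. For small $\rho$, the contraction principle gives a solution of \eqref{ode} on $(0,1]$ with $|\mathbf x(r)|\le C\rho\,r^\mu$.

\step{Step 4. Two media with the same endpoint.} Let $\Psi$ be an eleven-dimensional space of step functions supported in $[1/2,3/4]$. For small $\psi\in\Psi$ put $h_2=1+\psi$. Let $\mathbf x_\psi$ be the continuous solution of \eqref{ode} that equals the solution of Step 3 for $r\le1/2$. It remains small on $(0,1]$ and defines a tensor $\bC_\psi$ through \eqref{moduli}. Solutions of analytic differential equations are analytic up to and beyond the ends of each step. So $\bC_\psi$ is piecewise analytic, with $E=\{0\}$. Distinct $\psi$ give distinct tensors.

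As $r\to0$, the matrix in \eqref{first} converges to a matrix with nonnegative eigenvalues. Every solution of \eqref{first} therefore satisfies $|v|+|rv'|=O(r^{-1/4})$, and the corresponding field $u$ lies in $H^1(\Omega)$. A point has zero capacity, so $\M_\lambda u=0$ in the whole ball. Thus $Z(1)$ is the matrix of $\Lambda^\Sigma(\lambda)$ on the vector spherical harmonics of degree $l$. These span a dense subspace of $H^{1/2}(\partial\Omega)$. Hence the DN map of $\bC_\psi$ depends only on $\mathbf x_\psi(1)\in\R^{10}$.

The map $\psi\mapsto\mathbf x_\psi(1)$ is continuous on a small ten-dimensional sphere about the origin of $\Psi$. By the Borsuk--Ulam theorem, this sphere contains a $\psi$ with $\mathbf x_\psi(1)=\mathbf x_{-\psi}(1)$. Then $\bC_\psi\ne\bC_{-\psi}$ have the same DN map. They agree for $r<1/2$ by construction, and for $r>3/4$ by backward uniqueness for \eqref{ode}.

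If $\lambda=0$, both tensors are constant and isotropic for $r<1/2$. Taking $\Psi\subset C_c^\infty(1/2,3/4)$ instead then gives tensors in $C^\infty(\overline\Omega)$. \qed

\end{document}
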